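# Effect of weak disorder on charge order in the two- and three-dimensional Coulomb glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lower critical dimension for charge order in the half-filled lattice Coulomb glass is two. The excess energy of any configuration is shown to equal the electrostatic energy of a charge sitting on its domain walls, and is therefore at least proportional to their area. In two dimensions, for every disorder $W>0$ and every temperature, the staggered magnetization vanishes at least as fast as $(\ln L)^{-1/4}$ with the system size $L$. The charge-ordered phase reported in simulations thus does not survive the thermodynamic limit. The ground state breaks into domains at a length $\exp(\Theta(W^{-4/3}))$, for which we obtain matching upper and lower bounds. In three dimensions we prove that charge order persists at weak disorder and low temperature.

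## 1. Introduction

In the Coulomb glass (CG), electrons occupy localised states with random energies and repel one another through an unscreened $1/r$ potential [1]. On a half-filled lattice the repulsion favours a checkerboard. Without disorder, crystalline order in Coulomb lattice gases was proved using reflection positivity [2], a property that random energies destroy. With disorder, the evidence for a charge-ordered phase in three dimensions (3d) is numerical [3–5].

The usual guide is the random field Ising model (RFIM). Imry and Ma [6] compared the wall energy $L^{d-1}$ of a domain with the random field energy $L^{d/2}$ and predicted a lower critical dimension $d_c=2$. Order in 3d was proved in [7–9], and its absence in 2d by Aizenman and Wehr [10]. Ding and Wirth [11] found the 2d breakup length $\exp(\Theta(W^{-4/3}))$, using the monotonicity of the ferromagnet.

These results do not cover the CG, whose interaction is neither summable nor monotone. The Aizenman–Wehr theorem requires pair interactions bounded by $r^{-3d/2}$ [12]. The quantitative bound for non-monotone 2d systems, $(\ln\ln L)^{-1/4}$, assumes that boundary conditions change the energy by at most a surface term [13]. The extensions of the 3d proof treat summable ferromagnetic couplings [14] or assume a Peierls condition [15].

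For the CG, Bhandari and Malik [16] argued that a square or cubic domain costs an energy proportional to its surface, and inferred $d_c\ge2$. Simulations in 2d indicated a first-order transition at $T=0$ and $W_c=0.2253$ [16, 17], and an ordered phase at $T>0$ [18]. This phase is still regarded as a difference between the CG and the RFIM [19].

In this paper we show that $d_c=2$. We first replace the estimate for regular domains by an exact formula for all domains, Eq. (3). We then prove that there is no charge order in 2d, Eq. (10), and find the breakup length, Eq. (14). Finally we prove that there is charge order in 3d, Eq. (20).

The model is defined in Sec. 2, and the domain energy is calculated in Sec. 3. In Sec. 4 we bound the charge fluctuations in 2d, and in Sec. 5 the order parameter. In Sec. 6 we show how to remove a domain wall in 3d, and in Sec. 7 we deduce long-range order. Section 8 contains the conclusions.

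## 2. Model

We take a periodic lattice of even side $L$ with $N=L^d$ sites, where $d=2$ or $3$. The charges $s_x=\pm1$ satisfy $\sum_xs_x=0$. The checkerboard is $s^*_x=(-1)^{x_1+\dots+x_d}$, and $\sigma_x=s^*_xs_x$ is the staggered spin. The Hamiltonian is

$$H(s,h)=U(s)-\sum_xh_x\sigma_x,\qquad U(s)=\frac12\sum_{x\ne y}G(x-y)s_xs_y, \tag{1}$$

where the $h_x$ are independent and uniform on $[-W,W]$. Energies are four times those of [16], so that $W$ has the same meaning as there.

The interaction $G$ is the periodic (Ewald) $1/r$ potential. It is defined on the space $X=(\mathbb R/L\mathbb Z)^3$ in 3d and $X=(\mathbb R/L\mathbb Z)^2\times\mathbb R$ in 2d. Reference [16] uses the inverse of the shortest distance instead, and we prove Eq. (10) for that convention too.

Thermal averages at temperature $T$ are written $\langle\cdot\rangle$, and all other averages $\mathbb E$. The order parameter of a region $\Lambda$ is $M_\Lambda=|\Lambda|^{-1}\sum_{x\in\Lambda}\sigma_x$, and $M$ is that of the whole lattice. A nearest-neighbour bond is *broken* if $\sigma_x\ne\sigma_y$. For a set $A$ of sites, $\partial A$ is its edge boundary, and $s^A$, $h^A$ are obtained by reversing signs in $A$. The positive constants $c,C$ do not depend on $L$, $W$ or $T$.

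Let $F(h)=T\ln\sum_se^{-H(s,h)/T}$. This function is even and is 1-Lipschitz in each $h_x$. Suppose the fields in a set $B$ are independent and bounded by $W$, and the others are fixed. The Efron–Stein inequality then gives

$$\operatorname{Var}F\le W^2|B|. \tag{2}$$

We give the proofs for $T>0$. Statements about the ground state, which is almost surely unique, follow by letting $T\to0$ at fixed $L$.

## 3. Energy of a domain

Let $C_x\subset X$ be the unit cube centred at $x$ in 3d, or the vertical column over the unit square centred at $x$ in 2d. Let $\omega_x$ be the harmonic measure on $\partial C_x$ seen from $x$. Its density is bounded, and positive inside each face. By symmetry each face has mass $1/2d$, and two neighbours give the same measure on their common face.

For any real vector $m$ with zero sum, put

$$q_m=\sum_xm_x\omega_x,\qquad \mathcal E(m)=2\pi\min\Big\{\int_X|E|^2:\ \operatorname{div}E=q_m\Big\}.$$

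The charge $q_s$ is $\pm1/d$ on each face that crosses a broken bond, and zero elsewhere. We claim that every configuration satisfies

$$U(s)-U(s^*)=\mathcal E(s)\ \ge\ c\times(\text{number of broken bonds}). \tag{3}$$

Bounds of this type for the lattice Green function were noted in [20], and localisation to cells is used in recent work on crystallization [21].

To prove (3), spread each charge uniformly over a sphere of radius $1/4$, and let $\Phi$ be the resulting potential. By the mean value property, $U(s)=\frac1{8\pi}\int|\nabla\Phi|^2+\text{const}$. Let $\psi_x$ be the potential of the unit charge at $x$, spread in the same way, when $\partial C_x$ is grounded. We extend $\psi_x$ by zero outside $C_x$.

Then $P=\Phi-\sum_xs_x\psi_x$ solves $-\Delta P=4\pi q_s$. It is harmonic inside each $C_x$, so $\int\nabla\psi_x\cdot\nabla P=0$, and

$$\int|\nabla\Phi|^2=N\int|\nabla\psi_0|^2+\int|\nabla P|^2 .$$

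The minimizing field is $E=-\nabla P/4\pi$, and $q_{s^*}=0$. This proves the equality.

For the inequality, take the ball of radius $1/4$ about the midpoint of a broken bond. Testing $\operatorname{div}E=q_s$ against a fixed bump function in this ball gives

$$\int_{\rm ball}|E|^2\ge c. \tag{4}$$

The balls are disjoint, so (3) follows.

The same decomposition, applied to a unit charge at $x$ and an opposite one at $y$, gives $\mathcal E(\mathbf 1_x-\mathbf 1_y)\le C$.

There is no upper bound of the form (3). In 3d, the wall of an isolated octahedral domain of radius $r$ carries charge of one sign, of total size $\sim r^2$. By Gauss's law its energy is at least $cr^3$. The surface law of [16] therefore fails for general shapes, and charged walls must be controlled in both dimensions.

## 4. Charge fluctuations in two dimensions

Let $\hat s(k)=\sum_xs_xe^{-ik\cdot x}$, where $k\in(2\pi/L)\mathbb Z^2$ lies in the Brillouin zone. Up to a constant, Ewald's formula gives

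$$U(s)=\frac1{2N}\sum_{k\neq0}J(k)|\hat s(k)|^2,$$

$$J(k)=\sum_{z\in\mathbb Z^2\setminus0}\frac{\operatorname{erfc}|z|}{|z|}e^{-ik\cdot z}+\sum_{g\in2\pi\mathbb Z^2}\frac{2\pi\operatorname{erfc}(|k+g|/2)}{|k+g|}+C_0 .$$

The difference $J(k)-2\pi/|k|$ is smooth on the zone. The constant $C_0$ has no effect at half filling, and we choose it so that $J(k)\ge2\pi/|k|$. We set $J(0)=0$ and use this formula to define $U$ for configurations of any total charge $Q(s)=\sum_xs_x$.

Let $V$ be the potential, $\hat V=J\hat s$. We write $J_0=N^{-1}\sum_kJ(k)\le C$ and $\Xi=1+W+T$.

*Long-wavelength charge.* We first show that, for every realization of the disorder,

$$\langle Y\rangle\le C\,\Xi^2,\qquad Y(s)=\frac1{N^2}\sum_{k\ne0}\frac{|\hat s(k)|^2}{|k|^2}. \tag{5}$$

For a function $u$ on the lattice, let $D(u)$ be the average of $(u_x-u_y)_+^2$ over pairs with $s_x=1$ and $s_y=-1$. Exchanging such a pair changes the energy by $\Delta H\le-2(V_x-V_y)+C+4W$. The exchange is injective, so $\langle\mathbf 1_{s_x=1,s_y=-1}e^{-\Delta H/T}\rangle\le1$. Since $t_+^2\le2T^2e^{t/T}$, we obtain $\langle D(V)\rangle\le C\Xi^2$.

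Let $\mathcal D$ be the square root of minus the lattice Laplacian $\Delta$. Its symbol is $\lambda(k)=(\sum_i4\sin^2(k_i/2))^{1/2}\le|k|$. The representation $\mathcal D=c\int_0^\infty(1-e^{t\Delta})t^{-3/2}dt$ shows that it is symmetric, with zero row sums and nonpositive off-diagonal entries. Hence $\sum_x(\mathcal Du)_xf(u_x)\ge0$ for every increasing $f$.

Suppose that $\sum_xu_x=0$ and $|\mathcal Du-s|\le1/2$ at every site. Let $Z_\pm$ be independent values of $u$ at sites with $s_x=\pm1$, sampled with weights $|(\mathcal Du)_x|$. The two total weights are equal, so the last inequality says that $Z_+$ stochastically dominates $Z_-$. With an independent copy $Z_+'$,

$$\operatorname{Var}Z_+=\mathbb E(Z_+-Z_+')_+^2\le\mathbb E(Z_+-Z_-)_+^2\le CD(u).$$

The same bound holds for $\operatorname{Var}Z_-$. It also holds for $(\mathbb EZ_+-\mathbb EZ_-)^2$, because this difference is nonnegative. Therefore

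$$N^{-1}\sum_xu_x^2\le CD(u). \tag{6}$$

Take $u=\mathcal D^{-1}s$. Then $Y\le N^{-1}\sum_xu_x^2$. Also $N^{-1}\sum_x(2\pi u_x-V_x)^2\le C$, because $2\pi/\lambda-J$ is bounded. Thus $Y\le C+CD(V)$, which proves (5).

*Restoring half filling.* Let $\mathcal Z_Q$ be the partition function at total charge $Q\ge2$. Reversing a positive charge at $x$ changes $U$ by $2J_0-2V_x$. Since $\sum_{x:s_x=1}V_x=U(s)\ge0$, the change in $H$, averaged over the positive charges, is at most $2J_0+2W$.

There are $(N+Q)/2$ such moves from each configuration, and $(N-Q+2)/2$ moves into each configuration of charge $Q-2$. Jensen's inequality gives $\mathcal Z_{Q-2}\ge e^{-(2J_0+2W)/T}\mathcal Z_Q$. Negative $Q$ is treated in the same way. With $\kappa=J_0+W+T$, any field bounded by $W$ therefore satisfies

$$\sum_Qe^{-\kappa|Q|/T}\mathcal Z_Q\le2\mathcal Z_0. \tag{7}$$

*Cost of a randomly placed domain.* Take a polygon of diameter at most $2R$ and perimeter at most $5R$, where $1\le R<L/6$. Dilate it by a uniform factor in $[1,2]$, and rotate and translate it uniformly on the continuous torus. Call the result $A$. We show that every half-filled $s$ satisfies

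$$\mathbb E_A\big[U(s^A)-U(s)\big]\le CR\,Y(s),\qquad\mathbb E_A\,Q(s^A)^2\le CR^2\,Y(s). \tag{8}$$

The continuum indicator obeys $\|\mathbf 1_A-\mathbf 1_{A+z}\|_2^2\le CR|z|$. Averaging over $|z|\le1/t$ and using Plancherel's theorem gives $\int_{|p|\ge t}|\hat{\mathbf 1}_A|^2\le CR/t$. The random rotation and dilation turn this into the pointwise bound $\mathbb E_A|\hat{\mathbf 1}_A(p)|^2\le CR/|p|^3$. Parseval's identity in the translation variable now gives, for $p\ne0$ in the zone,

$$a(p):=\mathbb E_A\Big|\sum_{x\in A}e^{-ip\cdot x}\Big|^2=\sum_{g\in2\pi\mathbb Z^2}\mathbb E_A|\hat{\mathbf 1}_A(p+g)|^2\le\frac{CR}{|p|^3}. \tag{9}$$

Writing $s^A=s-2\cdot\mathbf 1_As$ and averaging over lattice translations, we find

$$\mathbb E_A\big[U(s^A)-U(s)\big]=\frac2{N^2}\sum_{k\ne0}|\hat s(k)|^2\ \frac1N\sum_pa(p)\big[J(k+p)-J(k)\big].$$

For $|p|\le|k|/2$, pairing $p$ with $-p$ replaces the bracket by a second difference, which is at most $C|p|^2/|k|^3$. For $|p|>|k|/2$ the bracket is at most $C/|k+p|$, with $k+p$ reduced to the zone, and it is negative at $p=-k$. By (9), each range contributes at most $CR/|k|^2$ to $N^{-1}\sum_p$. This gives the first bound in (8).

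For the second, note that $\mathbb E_AQ^2=4N^{-2}\sum_ka(k)|\hat s(k)|^2$ and $a(k)\le C\min(R^4,R/|k|^3)\le CR^2/|k|^2$.

## 5. Order parameter in two dimensions

Our main result in 2d is the following. For all $W>0$ and $T\ge0$, and every square $\Lambda$ of side $2\le L_0\le L$,

$$\boxed{\ \mathbb E\langle|M_\Lambda|\rangle\le C\left(\frac{(1+W+T)^2}{W(\ln L_0)^{3/4}}\right)^{1/3}.\ } \tag{10}$$

We reverse a domain whose wall is rough on many scales, and bias the disorder slightly in favour of the reversal. If the system were ordered, this would gain more energy than the wall costs. But the bias is almost invisible after averaging over the shape of the wall, so there can be no such gain. The multiscale wall follows [11, 22]. Here it is chosen independently of the disorder, which allows us to use (8) and removes the need for monotonicity.

*The domain.* We may assume that $L_0$ is large. Put $R=L_0^{1/3}$ and $K=\lfloor\log_8\sqrt R\rfloor$. For each generation $j=1,\dots,K$, divide $[0,R]$ into intervals $I$ of length $r_j=8^{-j}R$, and give each interval an independent fair sign $\epsilon_I$. Define

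$$f_j(t)=K^{-1/2}\sum_{I\text{ in generation }j}\epsilon_I\operatorname{dist}(t,\mathbb R\setminus I),\qquad g_j=f_1+\dots+f_j,\qquad g_0=0.$$

The polygon is $\{(t,y):0\le t\le R,\ g_K(t)\le y\le R\}$. The derivatives $f_j'$ are orthogonal, so $\int(g_K')^2=R$ and the perimeter is at most $5R$.

The *core* of an interval $I$ of generation $j$ is the parallelogram in which $t$ lies in the middle half of $I$ and $|y-g_{j-1}(t)|<K^{-1/2}r_j/8$. It depends only on the signs of earlier generations.

Measure heights in units of $K^{-1/2}r_j$. On the middle half of $I$ we have $|f_j|\ge1/4$. Later generations move the wall by at most $1/14$, and later cores have half-height at most $1/64$. Since $1/4-1/14-1/64>1/8$, the cores are disjoint. For the same reason, the core of $I$ lies outside the polygon if $\epsilon_I=1$ and inside it if $\epsilon_I=-1$.

Now place the whole figure at random as in Sec. 4. It lies in a disc $B$ of radius $3R$ that does not depend on the signs. Let $\chi=-1$ on $A$ and $\chi=1$ elsewhere, so that $\chi=\epsilon_I$ on the core of $I$.

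Let $n_I$ be the number of sites in this core. The core is convex, with area at least $K^{-1/2}r_j^2/8$ and perimeter at most $C\sqrt K\,r_j$. Since $r_j\ge\sqrt R\gg K$, we have $n_I\ge cK^{-1/2}r_j^2$. Hence

$$S:=\mathbb E\sum_I\sqrt{n_I}\ \ge\ cRK^{3/4}. \tag{11}$$

*The bias.* Fix $0<\eta\le1/2$. Put $v_x=\eta/\sqrt{n_I}$ on the core of $I$, and $v_x=0$ off the cores. Mark each site independently with probability $v_x$. Obtain $h^\pm$ from $h$ by adding $\pm\eta W$ at each marked site, unless the result would leave $[-W,W]$.

Let $\alpha(t)=\operatorname{sgn}(t)\mathbf 1_{|t|>(1-\eta)W}$, so that $\mathbb E\alpha(h_x)^2=\eta$. Given the figure, $h^\pm$ has density $\prod_x(1\pm v_x\alpha(h_x))$ relative to the original law. Since $\alpha$ is odd, $\chi h^\pm$ has density $\prod_x(1\pm\chi_xv_x\alpha(h_x))$. We estimate

$$\Gamma=\mathbb E\max_\pm F(\chi h^\pm)-\mathbb EF(h)$$

from both sides.

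*Upper bound on $\Gamma$.* Condition on the placement and on the fields outside $B$. Let $\bar F(u)$ be the mean of $F$ under the density $\prod_{x\in B}(1+u_x\alpha(h_x))$. By (2), replacing $F(\chi h^\pm)$ by $\bar F(\pm\chi v)$ changes $\Gamma$ by at most $CWR$.

Switch on $\pm\chi v$ one core at a time, in order of generation. The core of $I$ changes $\bar F$ by $d_I+\epsilon_Io_I$, where $d_I$ and $o_I$ depend only on the preceding signs. The Lipschitz property gives $|o_I|\le W\sqrt{n_I}$. The martingale $\sum_I\epsilon_Io_I$ thus has second moment at most $W^2\,\mathbb E\sum_In_I\le CW^2R^2$.

The term $d_I$ is the mean of $(\rho-1)F$ before this core is switched on. Here $\rho=\frac12\sum_\pm\prod_x(1\pm v_x\alpha(h_x))$, with the product taken over the core. Writing $n=n_I$,

$$\mathbb E(\rho-1)^2=\tfrac12\big[(1+\eta^3/n)^n+(1-\eta^3/n)^n\big]-1\le\cosh\eta^3-1\le\eta^6 .$$

The Cauchy–Schwarz inequality and (2), applied to the core, give $|d_I|\le\eta^3W\sqrt{n_I}$. Altogether,

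$$\Gamma\le\eta^3WS+CWR. \tag{12}$$

*Lower bound on $\Gamma$.* For half-filled $s$,

$$H(s,h)-H(s^A,\chi h^\pm)=\sum_x(h_x^\pm-h_x)\sigma_x-\big[U(s^A)-U(s)\big].$$

Add the inequalities (7) for the two fields $\chi h^\pm$. Keep only the configurations $s^A$, and for each of them the better sign. Jensen's inequality in the Gibbs state of $h$ gives

$$\max_\pm F(\chi h^\pm)+T\ln4-F(h)\ge\Big\langle\max_\pm\sum_x(h^\pm_x-h_x)\sigma_x-U(s^A)+U(s)-\kappa|Q(s^A)|\Big\rangle .$$

This Gibbs state is independent of the figure and of the marks. Averaging over the marks, and then using (5) and (8), we get

$$\Gamma\ge\eta W\,\mathbb E\Big[\Big\langle\Big|\sum_xv_x\sigma_x\Big|\Big\rangle-\eta\sum_xv_x\Big]-CR\,\Xi^2 .$$

The disorder-averaged law of $\sigma$ is translation invariant. For fixed $v$, average over its translates by the points of $\Lambda$ and use the triangle inequality. This gives

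$$\mathbb E_h\Big\langle\Big|\sum_xv_x\sigma_x\Big|\Big\rangle\ge\big(\mathbb E\langle|M_\Lambda|\rangle-CR/L_0\big)\sum_xv_x .$$

Finally, $\mathbb E\sum_xv_x=\eta S$. Comparison with (12) and (11) yields

$$\mathbb E\langle|M_\Lambda|\rangle\le2\eta+\frac{CR}{L_0}+\frac{C\,\Xi^2}{\eta^2WK^{3/4}} .$$

Choose $\eta^3=\Xi^2/(WK^{3/4})$. If this gives $\eta>1/2$, then (10) is trivial. Otherwise (10) follows, because $R/L_0\le CK^{-1/4}\le C\eta$.

*The breakup length.* For a bound in the other direction we use the Leighton–Shor–Talagrand estimate [22], in the form given in Sec. 2 of [11]. For independent standard Gaussian variables $\xi_x$ in a planar square of side $L$,

$$\mathbb E\max_{A\neq\emptyset}\frac{|\sum_{x\in A}\xi_x|}{|\partial A|}\le C(\ln L)^{3/4}. \tag{13}$$

It is stated there for connected sets, and extends to all sets by splitting into components. By the contraction principle it also holds for $h_x/W$.

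It applies on the torus to sets with $|A|\le N/2$. Indeed, cutting the torus open adds at most two boundary edges for each row or column that meets $A$. Such a line either contains an edge of $\partial A$ or is full, and by isoperimetry there are at most $2|A|/L\le C|\partial A|$ full lines.

Let $A$ be the set of minority staggered spins in the ground state. Comparing with the majority checkerboard and using (3) gives $c|\partial A|\le2|\sum_{x\in A}h_x|$. By Markov's inequality, the ground state is a perfect checkerboard with probability at least $1-Cz$, where $z=W(\ln L)^{3/4}$. Thus, for $T=0$ and $W\le1$,

$$\boxed{\ 1-Cz\ \le\ \mathbb E|M|\ \le\ Cz^{-1/3}.\ } \tag{14}$$

Order is lost when $\ln L$ is of order $W^{-4/3}$. Equivalently, the apparent critical disorder of a finite sample is of order $(\ln L)^{-3/4}$.

*The shortest-distance convention.* We now check (10) for the interaction of [16]. We may assume that $L$ is large and $\Xi\le\ln L$, since (10) is otherwise trivial.

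The interaction is $G(x)+\varrho(x)$, where $\varrho(x)=L^{-1}\varphi(x/L)$. The function $\varphi$ is periodic and continuous, and it is smooth on the closed square $[-\frac12,\frac12]^2$. The lattice derivatives satisfy $|\nabla\varrho|\le CL^{-2}$ everywhere, and $|\Delta\varrho|\le CL^{-3}$ except at $O(L)$ sites. Hence

$$|\hat\varrho(k)|\le\frac C{L|k|^2},\qquad\sum_k\lambda^3|\hat\varrho|^2\le\Big(\sum_k\lambda^2|\hat\varrho|^2\sum_k\lambda^4|\hat\varrho|^2\Big)^{1/2}\le\frac C{\sqrt L}. \tag{15}$$

For $n\ne0$, the Fourier coefficient $\hat\varphi(n)$ is minus the Abel-regularized integral of $e^{-2\pi in\cdot r}/|r|$ outside the square. Apply Green's identity to this integral. The boundary terms containing the derivative of the exponential cancel between opposite sides. Each of the other two terms is bounded by $\oint|\partial_\nu|r|^{-1}|=8\sqrt2$. So

$$|\hat\varphi(n)|\le\frac{16\sqrt2}{4\pi^2|n|^2}<\frac{0.58}{|n|}.$$

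For bounded $n$ we have $\hat\varrho(2\pi n/L)/L\to\hat\varphi(n)$, and for large $n$ we use (15). It follows that $|\hat\varrho(k)|\le0.6\,(2\pi/|k|)$ for all $k\ne0$.

The new symbol $J+\hat\varrho$ is therefore positive and comparable to $1/|k|$. The proofs of (7) and of the bound on $\langle D(V)\rangle$ are unchanged.

To prove (5), apply (6) to $u=\mathcal D^{-1}s+\varrho*s/2\pi$, whose symbol is at least $0.4/|k|$. By (15) and the Cauchy–Schwarz inequality, $|\mathcal Du-s|\le CL^{-1/4}(U/N)^{1/2}$. This is at most $1/2$ unless $U>cN\sqrt L$. Comparison with the checkerboard shows that this event has Gibbs probability at most $e^{-N}$, which is negligible because $Y\le L^2$.

Finally, $\varrho$ adds at most $C(R^2Y+R^4)/L\le CR(Y+1)$ to the first bound in (8). The proof of (10) then goes through as before.

## 6. Properties of the domains in three dimensions

Reversing a domain in 3d changes its interaction with all the other charged walls, so (3) alone does not give a Peierls argument. We will instead cut off the electric field around a wall, and terminate its flux on a small number of extra charges. This adapts the screening idea of [23] to lattice charges.

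Let $w$ be a large fixed power of two, and put

$$\ell=w^4,\qquad b=w^{9/2}.$$

Let $L\ge8\ell$ be a power of two. Divide $X$ into closed *blocks* of side $\ell$, and these into *cells* of side $w$, all of them unions of cubes $C_x$. For a configuration $s$ with minimizing field $E$, write $e(D)=\int_D|E|^2$.

*Contours.* A block is *hot* if its energy $e$ exceeds $b$. It is *cold* if neither it nor any of its 26 neighbours is hot. By (4), the cube of side $3\ell$ around a cold block contains at most $Cb$ broken bonds. By the isoperimetric inequality, all but $Cb^{3/2}\ll\ell^3$ of its staggered spins have the same sign. We call this sign the *label* of the block. Cold blocks that touch have equal labels.

A *contour* is a connected component of the union of the non-cold blocks. It is *small* if its diameter in the maximum norm is at most $L/4$, and *large* otherwise. A small contour lifts to $\mathbb R^3$ and so has an interior. A cold block is *external* if it lies in no such interior.

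Let $\gamma$ be a connected union of $|\gamma|$ blocks. Its *ring* consists of the other blocks that touch it. We call $\gamma$ *admissible* if

1. at least $|\gamma|/81$ of its blocks are hot;
2. its ring is cold;
3. in each component of $X\setminus\gamma$, the ring blocks have a common label.

In that case let $\chi$ equal this label on each component, and let $\chi=1$ on $\gamma$.

Small contours are admissible. At least $1/27$ of the blocks of any contour are hot. Property 3 holds because each complementary component of a compact connected set in $\mathbb R^3$ has a connected boundary.

Small contours, taken together with their interiors, are nested or disjoint. A path of blocks therefore enters and leaves a maximal one with the same label. Hence two external blocks have the same label whenever they can be joined without crossing a large contour.

Large contours, if there are any, are treated together, as in [24]. Join them by shortest paths of blocks, and add every contour that touches these paths. Each large contour has more than $L/4\ell$ blocks and needs a path of at most $L/2\ell$ blocks. So at least a third of the resulting set is non-cold, which gives property 1. Its ring is cold and external, so the preceding paragraph gives property 3. This set is therefore admissible.

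*Removing a contour.* We claim that, for $w$ large enough and $\gamma$ admissible, there is a half-filled configuration $s'$ such that

$$s'=\chi s\ \text{ outside }\gamma\text{ and its ring},\qquad\mathcal E(s')\le\mathcal E(s)-cb|\gamma|. \tag{16}$$

It is enough to work with fractional charges. Given $m\in[-1,1]^N$ with zero sum, there is a half-filled $s'$ that equals $m$ wherever $m_x=\pm1$ and satisfies

$$\mathcal E(s')\le\mathcal E(m)+C\sum_x(1-m_x^2). \tag{17}$$

This is pipage rounding [25]. Since $\mathcal E$ is quadratic and $\mathcal E(\mathbf 1_x-\mathbf 1_y)$ is bounded, the right side is concave in each direction $\mathbf 1_x-\mathbf 1_y$ when $C$ is large. We can thus move two fractional coordinates, without increasing it, until one of them reaches $\pm1$. We repeat this step. A single fractional coordinate cannot be left over, because $N$ is even and the sum is zero.

We now construct $m$. Constants in the rest of this section do not depend on $w$.

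Let $\Sigma_j$ be the shell of cells at maximum-norm distance between $jw$ and $(j+1)w$ from $\gamma$. For $1\le j\le\ell/w-2$, the set $\Sigma^+=\Sigma_{j-1}\cup\Sigma_j\cup\Sigma_{j+1}$ lies in the ring. Put $\delta_x=\chi_xs_x-s^*_x$ outside $\gamma$, and $\delta_x=0$ in $\gamma$. In the ring, $\delta_x$ is nonzero only at minority spins. Let $n_\Sigma$ be the number of these in $\Sigma_j$.

The ring has at most $26|\gamma|$ blocks, all of them cold. By averaging over $j$, we can choose a shell with

$$e(\Sigma^+)\le Cw^{-3}b|\gamma|,\qquad n_\Sigma\le Cw^{-3}b^{3/2}|\gamma|,\qquad\operatorname{vol}\Sigma_j\le Cw^9|\gamma|. \tag{18}$$

Let $\theta$ rise linearly with the distance from $\gamma$, from $0$ at distance $jw$ to $1$ at distance $(j+1)w$, and be constant on either side. Put

$$\theta_x=\int\theta\,d\omega_x,\qquad g=\chi\nabla\theta\cdot E .$$

The function $g$ is the charge created by cutting off the field. It is supported in $\Sigma_j$.

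For each cell $D\subset\Sigma_j$, let $Q_D=\int_Dg$. Then $|Q_D|\le w^{1/2}e(D)^{1/2}\le w^{11/4}$. Choose a cell of $\Sigma_{j-1}$ that touches $D$. Spread $Q_D$ evenly over the $w^3/2$ sites of that cell at which $s^*$ has the sign opposite to $Q_D$, and call the resulting vector $f^D$.

A cell is chosen at most 26 times, so $f=\sum_Df^D$ satisfies $|f_x|\le52w^{-1/4}\le2$. It is supported where $\theta_x=0$. Therefore

$$m_x=s^*_x+\theta_x\delta_x+f_x$$

lies in $[-1,1]$. It equals $\chi_xs_x$ beyond the ring. By (18),

$$\sum_x(1-m_x^2)\le n_\Sigma+2\sum_D|Q_D|\le n_\Sigma+\frac2w\big(\operatorname{vol}\Sigma_j\cdot e(\Sigma_j)\big)^{1/2}\le Cw^{-1/4}b|\gamma|. \tag{19}$$

To bound $\mathcal E(m)$ we correct the trial field $\chi\theta E$. Since $q_{s^*}=0$, the charge that this field misses is

$$r=q_m-\operatorname{div}(\chi\theta E)=\sum_x\delta_x(\theta_x-\theta)\omega_x+\sum_D\big(q_{f^D}-g\mathbf 1_D\big).$$

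Each term has zero total charge, so $\sum_xm_x=0$. Only sites of $\Sigma_j$ contribute to the first sum.

Test $r$ against a smooth function $\zeta$. By the trace and Poincaré inequalities, the term for $x$ contributes at most $C|\delta_x|\,\|\nabla\zeta\|_{L^2(C_x)}$. For the term for $D$, subtract from $\zeta$ its mean over the concentric cube $D^*\subset\Sigma^+$ of side $3w$. The same inequalities bound the contribution by

$$Cw\big(\|f^D\|_2+\|g\|_{L^2(D)}\big)\|\nabla\zeta\|_{L^2(D^*)}\le Ce(D)^{1/2}\|\nabla\zeta\|_{L^2(D^*)}.$$

The cubes $D^*$ have bounded overlap, so

$$\Big|\int\zeta\,dr\Big|\le C\big(n_\Sigma+e(\Sigma_j)\big)^{1/2}\|\nabla\zeta\|_{L^2(\Sigma^+)}.$$

By the Riesz representation theorem, $r=\operatorname{div}E'$ for a field $E'$ supported in $\Sigma^+$, with $\int|E'|^2\le C(n_\Sigma+e(\Sigma_j))$. The field $\chi\theta E+E'$ has divergence $q_m$ and vanishes on $\gamma$. Hence

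$$\mathcal E(m)\le\mathcal E(s)-2\pi e(\gamma)+C\big(n_\Sigma+e(\Sigma^+)\big).$$

Now $e(\gamma)\ge b|\gamma|/81$, while all the error terms here and in (17) are at most $Cw^{-1/4}b|\gamma|$. This proves (16) for large $w$.

## 7. Order parameter in three dimensions

Our main result in 3d is the following. For every $\varepsilon>0$ there are $W_0,T_0>0$ such that, for $W\le W_0$, $T\le T_0$ and all sufficiently large $L=2^p$,

$$\boxed{\ \mathbb E\langle|M|\rangle\ge1-\varepsilon.\ } \tag{20}$$

Following Ding and Zhuang [9], we reverse the disorder together with the spins. The resulting change in free energy is controlled by the coarse graining of Fisher, Fröhlich and Spencer [26]. We give the argument in the form needed on the torus.

*The change in free energy.* Let $\mathcal A_n$ consist of the sets $A$ for which some connected set of at most $n$ sites contains the origin and meets every edge of $\partial A$. Put $\Delta_A=F(h^A)-F(h)$. We show that, for $\mu$ larger than a constant,

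$$\mathbb P\Big(\max_{A\in\mathcal A_n}\Delta_A>7\mu Wn\Big)\le e^{-c\mu^2n^{1/4}}. \tag{21}$$

Given the fields outside $A\triangle A'$, the difference $\Delta_A-\Delta_{A'}$ is odd in the remaining fields. It has mean zero, and McDiarmid's inequality gives

$$\mathbb P(\Delta_A-\Delta_{A'}>t)\le\exp\big(-t^2/(8W^2|A\triangle A'|)\big). \tag{22}$$

Let $A_k$ be the union of the dyadic cubes of side $2^k$ that are more than half filled by $A$. Since $|\partial A|\le6n$, the Poincaré inequality in each cube gives $|A\triangle A_k|\le C2^kn$.

Two adjacent cubes separated by a boundary face of $A_k$ together contain at least $c4^k$ edges of $\partial A$. So $A_k$ has at most $Cn4^{-k}$ boundary faces. Once this number is less than one, or $2^k=L$, the set $A_k$ is empty or is the whole lattice. Then $\Delta_{A_k}=0$, and we stop.

Each boundary face lies within $C2^k$ of the connected set, which can be toured from the origin in $2n$ steps. If the faces are listed in the order of this tour, their successive displacements have total length at most $Cn$. The faces determine $A_k$ up to complement. Counting such lists shows that there are at most $\exp(C(k+1)n4^{-k})$ possible pairs $(A_k,A_{k+1})$.

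Apply (22) to these pairs with $t_k=\mu Wn2^{-k/4}$. The probability that some increment at level $k$ exceeds $t_k$ is at most

$$\exp\big(C(k+1)n4^{-k}-c\mu^2n2^{-3k/2}\big).$$

Only levels with $2^k\le C\sqrt n$ occur, and $\sum_kt_k\le7\mu Wn$. Summing over $k$ proves (21).

Now take $\mu=W^{-1/2}$ and sum over $n$. With probability tending to one as $W\to0$, uniformly in $L$,

$$\Delta_A\le7\sqrt W\,n\quad\text{for all }n\text{ and all }A\in\mathcal A_n. \tag{23}$$

*The Peierls sum.* Fix a disorder satisfying (23). Fix also a pair $(\gamma,\chi)$, with $\gamma$ at most $2|\gamma|$ blocks away from the block containing the origin. The set $A=\{\chi=-1\}$ belongs to $\mathcal A_n$ for some $n\le C\ell^3|\gamma|$.

If $\gamma$ is admissible for $s$, with sign function $\chi$, then (3) and (16) give

$$H(s',h^A)\le H(s,h)-cb|\gamma|+54W\ell^3|\gamma|.$$

The map $s\mapsto s'$ is at most $2^{27\ell^3|\gamma|}$-to-one. The Gibbs probability of $(\gamma,\chi)$ is therefore at most

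$$2^{27\ell^3|\gamma|}\exp\Big(-\frac{|\gamma|}T\big[cb-54W\ell^3-C\sqrt W\ell^3\big]\Big).$$

The number of such pairs of a given size is at most $C^{|\gamma|}$, since $\gamma$ is connected and has at most $26|\gamma|$ complementary components. At fixed $w$, the sum of these probabilities tends to zero as $W,T\to0$, uniformly in $L$.

Such a pair occurs whenever there is a large contour. One also occurs whenever the block at the origin belongs to a small contour or to its interior. Let $\pi_0$ be the disorder-averaged probability that one of these events happens. We have shown that $\pi_0\to0$ as $W,T\to0$.

When there is no large contour, all external blocks have the same label. In each of them, the fraction of spins that disagree with the label is at most $Cb^{3/2}/\ell^3=Cw^{-21/4}$. By translation invariance,

$$\mathbb E\langle|M|\rangle\ge1-2\pi_0-Cw^{-21/4}.$$

Choosing first $w$ large, and then $W_0$ and $T_0$ small, proves (20).

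## 8. Conclusions

We have proved that arbitrarily weak disorder destroys charge order in the 2d lattice CG, and that the order survives weak disorder in 3d. The heuristic inequality $d_c\ge2$ of [16] is thereby replaced by the result $d_c=2$.

In 2d, the absence of order holds at all temperatures and for both conventions for the periodic interaction. The ordered phases reported in [16–18] must therefore be finite-size effects. For the Ewald interaction at $T=0$, the apparent critical disorder decreases as $(\ln L)^{-3/4}$, which is slow enough to resemble a nonzero limit. The breakup length has the same exponent as in the RFIM, although the CG has neither summable couplings nor monotonicity.

Our constants are not optimized, so the bounds do not predict the crossover at a given size or the location of the 3d phase boundary. The order of the 3d transition and the existence of a glass phase at strong disorder are not addressed here.
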